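# Volterra dislocations without separation: from strain-gradient plasticity to the sharp Read–Shockley law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Γ-limit of the nonlinear elastic energy of a planar body with about $n$ Volterra edge dislocations of size $\varepsilon$, throughout the range $1\ll n\ll1/\varepsilon$. The dislocations need not be separated, and the energy density may take the value $+\infty$. The energy scale is $n\varepsilon^2\log(1/(n\varepsilon))$. For $n\lesssim|\log\varepsilon|$ the limit is strain-gradient plasticity. For larger $n$ it is a grain boundary energy with the exact Read–Shockley constant. The main tool is a bound on the total Burgers vector of an arbitrary cluster of $k$ holes that loses only a factor $\sqrt k$.

## 1. Introduction

Kupferman and Maor [KM] describe a dislocated body by a closed frame field $P$, with energy $\int W(\nabla f\,P^{-1})\det P$. They prove that this energy, divided by $\max\{n^2\varepsilon^2,n\varepsilon^2|\log\varepsilon|\}$, Γ-converges to the strain-gradient functional of Garroni, Leoni and Ponsiglione [GLP]. They assume:

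- **(H1)** the dislocations are at mutual distance at least $\varepsilon^{o(1)}$;
- **(H2)** $\log n\ll|\log\varepsilon|$;
- **(H3)** $W\le C\operatorname{dist}^2(\cdot,SO(2))$.

Their compactness theorem also assumes an a priori rate for $\|P-I\|_{L^2}$. They ask whether these assumptions can be removed, and what happens at the lower, self-energy scale when $n\gg|\log\varepsilon|$.

To my knowledge, the best results in related models are the following.

- Separation has been removed in *linear* elasticity, by De Luca, Garroni and Ponsiglione [DGP] for $n\sim1$ and by Ginster [G1] for $n\sim|\log\varepsilon|$.
- The nonlinear results that identify the self-energy [SZ, MSZ1, MSZ2, G2, ADPP] assume separation. In that setting (H3) was removed in [MSZ2].
- For $n\gg|\log\varepsilon|$, Fanzon, Palombaro and Ponsiglione [FPP] found the limit at the self-energy scale in the linear model, under (H1) and (H2).
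- For grain boundaries of fixed angle $\theta$, Lauteri and Luckhaus [LL] and Fortuna, Garroni and Spadaro [FGS] treat a nonlinear model without separation. They bound the boundary energy above and below by different multiples of $\varepsilon\theta|\log\theta|$, and [FGS] proves Γ-convergence to a cell formula. Scardia and Tolotti [ST] give an upper bound for general lattices.

**What is new.** We remove (H1), (H2), (H3) and the rate assumption together. We identify the limit at the self-energy scale for every $n\to\infty$ with $n\varepsilon\to0$. In particular we obtain matching upper and lower constants for grain boundaries of angle $\theta=n\varepsilon$, however slowly $\theta$ tends to zero. Beyond (H2) the answer changes: if $n=\varepsilon^{-\alpha}$, the energy per dislocation is smaller by the factor $1-\alpha$. Our results concern the Volterra model, and do not cover bounded $n$ or fixed $\theta$.

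We use a variant of the ball construction of Jerrard and Sandier [J, S]. The preliminary deletion of neutral clusters follows an idea of [G1]. The weighted contour estimate in Section 4 is inspired by the foliation lemma of [LL].

## 2. Setting and results

Matrices carry the operator norm. The rotation by $\pi/2$ is $\mathsf j$, and $x^\perp=\mathsf jx$. Put $\operatorname{curl}A=\partial_1(Ae_2)-\partial_2(Ae_1)$ and $\kappa(x)=x^\perp/(2\pi|x|^2)$. Then
$$\operatorname{curl}(b\otimes\kappa)=b\delta_0,\qquad \operatorname{curl}(w\mathsf j)=-Dw .$$
A disc $B$ has radius $r(B)$, and $tB$ is its concentric dilate.

Fix a bounded, simply connected Lipschitz domain $\Omega\subset\mathbb R^2$, a lattice $\mathbb L\subset\mathbb R^2$ of rank two, and $\Lambda\ge1$. Let $W:\mathbb R^{2\times2}\to[0,\infty]$ be Borel, with
$$W(RA)=W(A)\ \ (R\in SO(2)),\qquad W\ge c\operatorname{dist}^2(\cdot,SO(2)),\qquad W(I+A)=Q(A)+o(|A|^2),$$
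where $Q$ is a quadratic form. It follows that $Q(A)=Q(\operatorname{sym}A)$. For the upper bound we also assume that $W$ is bounded on $\{|A-I|\le1/5\}$.

### Known facts

**(F1)** [FJM; CS, §2.4] Let $1<p<\infty$, let $B$ be a disc and let $g\in W^{1,p}(B;\mathbb R^2)$. Some $R\in SO(2)$ satisfies $\|\nabla g-R\|_{L^p(B)}\le C_p\|\operatorname{dist}(\nabla g,SO(2))\|_{L^p(B)}$.

**(F2)** [GLP, Corollary 6; KM, §4.3] There are fields $\beta_b$, linear in $b$, smooth away from $0$ and homogeneous of degree $-1$, with $\operatorname{curl}\beta_b=b\delta_0$ and the following property. The quadratic form $I_0(b)=\int_{|x|=1}Q(\beta_b)$ is positive definite, and every curl-free $\beta\in L^2(\{r<|x|<r'\})$ with circulation $b$ satisfies
$$\int Q(\beta)\ge I_0(b)\log(r'/r)-C|b|^2 .$$

**(F3)** [GLP; KM, §4.4] The function
$$\Sigma(\xi)=\min\Big\{\sum c_vI_0(v):\ \xi=\sum c_vv,\ c_v\ge0,\ v\in\mathbb L\setminus\{0\}\Big\}$$
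is a norm. The minimum is attained using a fixed finite set of vectors $v$. Note that
$$\varepsilon\Sigma(b)\le I_0(b)\qquad\text{for }b\in\varepsilon\mathbb L. \tag{1}$$
We write $\int\Sigma(\mu)$ for $\int\Sigma(d\mu/d|\mu|)\,d|\mu|$. On open sets this is weak-* lower semicontinuous.

**(F4)** [GLP, generalized Korn inequality] If $J\in L^1(\Omega)$, $\operatorname{sym}J\in L^2(\Omega)$ and $\operatorname{curl}J$ is a finite measure, then $J\in L^2(\Omega)$.

### Configurations

A *configuration* at scale $\varepsilon$ consists of:

- finitely many points $x_i\in\Omega$, Burgers vectors $b_i\in\varepsilon\mathbb L\setminus\{0\}$, and cores $\overline B(x_i,r_i)$ with $|b_i|\le r_i\le\Lambda|b_i|$;
- a matrix field $P$ on $M=\Omega\setminus\bigcup_i\overline B(x_i,r_i)$ with $|P-I|\le1/4$, such that $P-\sum_ib_i\otimes\kappa(\cdot-x_i)$ is a gradient on $M$;
- a deformation $f\in H^1(M;\mathbb R^2)$.

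The cores may overlap each other and $\partial\Omega$. Every convergent sequence of bodies in the sense of [KM] is of this form once its cores are enlarged by a fixed factor (Section 8). Set
$$F=\nabla f\,P^{-1},\qquad E(O)=\int_{O\cap M}W(F)\det P,\qquad E=E(\Omega),$$
$$E^{\rm core}=\varepsilon\sum_i|b_i|,\qquad\mu_\varepsilon=\sum_ib_i\delta_{x_i}.$$
As in [DGP, G1], the term $E^{\rm core}$ prevents overlapping cores from removing the body at no cost. It does not contribute to the limit. For the bodies of [KM] it is redundant: their cores have disjoint collars, so $E^{\rm core}\le CE$ by the single-dislocation bound of [KM, §4.2].

Let $n=n_\varepsilon\to\infty$ with $n\varepsilon\to0$. Define
$$\theta=n\varepsilon,\qquad\ell=\log(1/\theta),\qquad h^2=n\varepsilon^2\ell=\varepsilon\theta\ell .$$
Assume that $\lambda=\lim\theta/h\in[0,\infty]$ exists. The case $\lambda=\infty$ is the case $n\gg|\log\varepsilon|$. Put $a=h$ if $\lambda<\infty$, and $a=\theta$ if $\lambda=\infty$.

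Configurations *converge to* $(\mu,J,S)$ if $\int_M|P-I|\to0$, $\mu_\varepsilon/\theta\to\mu$ in distributions, and for some $R_\varepsilon\in SO(2)$,
$$J_\varepsilon:=1_M\frac{R_\varepsilon^TF-I}{a}\rightharpoonup J\ \text{ in }L^1_{\rm loc}(\Omega),\qquad S_\varepsilon:=1_M\frac{\sqrt{F^TF}-I}{h}\rightharpoonup S\ \text{ in }L^2(\Omega).$$

Let $\mathcal A_\lambda$ consist of the triples in which $\mu$ is a finite $\mathbb R^2$-valued measure, $J,S\in L^2(\Omega)$, $S$ is symmetric, and
$$\begin{cases}S=\operatorname{sym}J,\quad\operatorname{curl}J=-\lambda\mu,&\text{if }\lambda<\infty,\\ J=w\mathsf j,\quad\mu=Dw\ \text{ for some }w\in BV(\Omega),&\text{if }\lambda=\infty.\end{cases}$$
Define
$$\mathcal F_\lambda(\mu,J,S)=\int_\Omega Q(S)\,dx+\int_\Omega\Sigma(\mu)\quad\text{on }\mathcal A_\lambda,$$
and $\mathcal F_\lambda=+\infty$ elsewhere.

**Theorem 1.** *Let $1\ll n\ll1/\varepsilon$.*

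1. *If $\int_M|P-I|\to0$ and $E+E^{\rm core}\le Ch^2$, then a subsequence converges to an element of $\mathcal A_\lambda$, with $J_\varepsilon$ bounded in $L^{3/2}_{\rm loc}(\Omega)$.*
2. *If configurations converge to $(\mu,J,S)$ and $E^{\rm core}\le Ch^2$, then $\liminf E/h^2\ge\mathcal F_\lambda(\mu,J,S)$.*
3. *Every $(\mu,J,S)\in\mathcal A_\lambda$ is the limit of configurations with $r_i=|b_i|$, $E^{\rm core}=o(h^2)$ and $E/h^2\to\mathcal F_\lambda(\mu,J,S)$.*

*In particular $(E+E^{\rm core})/h^2$ Γ-converges to $\mathcal F_\lambda$.*

The condition $\int_M|P-I|\to0$ carries no rate. It identifies the limit body with $\Omega$. The energy cannot do this, because it is invariant under changes of chart.

**Corollary 2.** *For the bodies and the convergence of [KM], their Γ-convergence theorem holds for all $1\ll n\ll1/\varepsilon$ and all $W$ as above, without (H1)–(H3). That is, $E/\max\{n^2\varepsilon^2,n\varepsilon^2|\log\varepsilon|\}$ Γ-converges to*
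$$\begin{cases}\int Q(J)+\int\Sigma(\mu),\ \text{ subject to }\operatorname{curl}J=0,&n\ll|\log\varepsilon|,\\ \int Q(J)+\int\Sigma(\mu),\ \text{ subject to }\operatorname{curl}J=-\mu,&n=|\log\varepsilon|,\\ \int Q(J),\ \text{ subject to }\operatorname{curl}J=-\mu,&n\gg|\log\varepsilon|.\end{cases}$$

**The Read–Shockley constant.** Take $\lambda=\infty$, $S=0$, and let $w$ jump by $1$ across a line with normal $\nu$. By Theorem 1, the optimal energy per unit length of this boundary is
$$(1+o(1))\,\Sigma(\nu)\,\varepsilon\theta\log(1/\theta).$$
For isotropic $Q$ we have $I_0(b)=c_*|b|^2$. If also $\mathbb L=\mathbb Z^2$, then $\Sigma(\nu)=c_*(|\nu_1|+|\nu_2|)$. This is the leading term of the formula of Read and Shockley [RS], obtained here without an ansatz on the arrangement of the dislocations.

## 3. Local estimates

A *pair* on an open set $O$ consists of $f\in H^1_{\rm loc}(O;\mathbb R^2)$ and a curl-free field $P$ with $|P-I|\le1/2$. Define $F$ and $E$ as before, and put $\mathcal D(O)=\int_O\operatorname{dist}^2(F,SO(2))$. Then $\mathcal D\le CE$.

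Line integrals of $P$ are defined through its local Lipschitz potentials. On almost every circle of a concentric family they agree with the usual integrals. Since $f$ is single-valued, for closed curves $\gamma$ and constant matrices $R$,
$$R\oint_\gamma P=\oint_\gamma(R-F)P. \tag{2}$$

We use two elementary facts repeatedly. First, replacing a chord of a circle by the shorter arc multiplies its length by at most $\pi/2$. So two points $x,y$ of an annulus can be joined inside it by a path of length at most $\frac\pi2|x-y|$. Second, suppose $\Psi-\mathrm{id}$ is $t$-Lipschitz on some set, with $t<1$. Kirszbraun's theorem extends it to the plane with the same constant. The extended $\Psi$ is an orientation-preserving homeomorphism that multiplies distances by factors in $[1-t,1+t]$.

**Lemma 3.**

(a) *For a pair on a disc $3B$ and $p\in\{3/2,2\}$, some $R\in SO(2)$ satisfies $\|F-R\|_{L^p(B)}\le C\|\operatorname{dist}(F,SO(2))\|_{L^p(3B)}$.*

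(b) *A pair on the annulus $4B\setminus B$ with circulation $b$ satisfies $|b|^2\le C\mathcal D(4B\setminus B)$.*

(c) *If in (b) $b=0$ and $|P-I|\le1/4$, there is a pair on $4B$ that agrees with $(f,P)$ outside $3B$ and satisfies $\widetilde{\mathcal D}(3B)\le C\mathcal D(4B\setminus B)$.*

*Proof.* (a) Write $B=B(x,r)$ and $P=\nabla\Psi$. Then $\Psi-\mathrm{id}$ is $\frac12$-Lipschitz, so $\Psi(B)\subset B(\Psi(x),3r/2)\subset\Psi(3B)$. Apply (F1) to $f\circ\Psi^{-1}$ on the middle disc.

By chaining discs, (a) also gives
$$\|F-R\|_{L^2(O')}^2\le C\,\mathcal D(O) \tag{3}$$
for connected $O'\Subset O$ and some $R\in SO(2)$. The constant depends on $O',O$ and is invariant under scaling.

(b) Use (3) on $3B\setminus2B$, and average (2) over the concentric circles in this annulus.

(c) Now $P=\nabla\Psi$, and $\Psi-\mathrm{id}$ is Lipschitz with constant $\pi/8<1/2$. Extend it and put $\tilde P=\nabla\Psi$. Take $R$ as in (b), and let $c$ be the mean of $f-R\Psi$ on $3B\setminus2B$. Let $\zeta$ be a standard cutoff, equal to $0$ on $2B$ and $1$ outside $3B$. Put $\tilde f=R\Psi+c+\zeta(f-R\Psi-c)$. The estimate follows from (3) and Poincaré's inequality. ∎

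The next two lemmas use the standard linearization argument of [FJM, SZ, KM].

**Lemma 4.** *Let $O$ be bounded, $t_m\to0^+$, and $Y_m\rightharpoonup Y$ in $L^2(O)$. Let $\omega_m\ge0$ tend to $1$ in measure. Then $\liminf t_m^{-2}\int_OW(I+t_mY_m)\,\omega_m\ge\int_OQ(Y)$.*

*Proof.* Let $\chi_m$ be the indicator of $\{|Y_m|\le t_m^{-1/2},\ \omega_m\ge1-\eta\}$. It tends to $1$ in measure, so $\chi_mY_m\rightharpoonup Y$. The rescaled integral is at least $(1-\eta)\int Q(\chi_mY_m)-o(1)$. Use the convexity of $Q$ and let $\eta\to0$. ∎

**Lemma 5.** *For $\eta\in(0,1)$ there are $K\ge10^4$ and $\delta>0$ such that every pair on an annulus $KB\setminus B$ with circulation $|b|\le\delta r(B)$ satisfies*
$$E(KB\setminus B)\ge(1-\eta)I_0(b)\log K.$$

*Proof.* Choose $K\ge10^4$ so that $I_0(b)\log(K/40)-C>(1-\eta)I_0(b)\log K$ for all unit vectors $b$, with $C$ from (F2). By scaling, let $B$ be the unit disc. Suppose the claim fails for pairs with circulations $b_m\to0$. Then $t_m=|b_m|>0$, the energies are $O(t_m^2)$, and we may assume $b_m/t_m\to b$.

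Write $P_m-b_m\otimes\kappa=\nabla\Psi_m$. For large $m$ the map $\Psi_m-\mathrm{id}$ is $\frac45$-Lipschitz. Extend it and normalize $\Psi_m(0)=0$. The preimage of $O=\{4<|y|<K/10\}$ lies in $\{2<|x|<K/2\}$.

Use $y=\Psi_m(x)$ as the coordinate. This preserves $F_m$, the energy and the circulation. It replaces $P_m$ by a curl-free field $\hat P_m=I+O(t_m)$.

By (3), $Y_m=(R_m^TF_m-I)/t_m$ is bounded in $L^2(O)$ for suitable rotations $R_m$. Let $Y$ be a weak limit. The fields $Y_m\hat P_m$ have the same limit, and they are curl-free with circulation $-b_m/t_m$. Hence $Y$ is curl-free with circulation $-b$. Lemma 4 with $\omega_m=\det\hat P_m$, together with (F2), contradicts the choice of $K$. ∎

## 4. The cluster estimate

Call a finite family of closed discs *reduced* if no subfamily with at least two members lies in a closed disc whose radius is the sum of their radii. The members of a reduced family are disjoint, and
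$$\text{the members inside any closed disc of radius }r\text{ have total radius at most }r. \tag{4}$$

Every finite family has a *reduction*: repeatedly replace an offending subfamily by a disc that contains it and has the same total radius. Each original disc then lies in a *parent*, whose radius is the sum of the radii of its *children*. A parent with a single child equals that child.

A *$K$-step* takes a family $\mathcal B$ to a reduction of $\{KB:B\in\mathcal B\}$. We call the parent of $KB$ also the parent of $B$. A $K$-step multiplies the total radius by $K$.

**Proposition 6.** *Let $K\ge10^4$. Apply two $K$-steps to a family of disjoint closed discs. Let $G$ be one of the resulting discs, and let $B_1,\dots,B_k$ be the original discs inside it. Consider a pair on $\operatorname{int}G\setminus\bigcup B_i$, with circulation $b_i$ around $B_i$. Then*
$$\Big|\sum_{i=1}^kb_i\Big|^2\le Ck\,\mathcal D\Big(G\setminus\bigcup_iB_i\Big),$$
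*with an absolute constant $C$.*

*Proof.* By approximation we may assume that $f$ is smooth. Write $B_i=\overline B(x_i,r_i)$, and set
$$X=\{x_1,\dots,x_k\},\qquad d=\operatorname{dist}(\cdot,X),\qquad O=\operatorname{int}G\setminus\bigcup_i2B_i .$$

**Step 1: a cover in which the holes are sparse.** Let $B'$ range over the children of $G$. These form a reduced family, and $KB'\subset G$. Define the $\frac1{100}$-Lipschitz function
$$\rho(x)=\max_{B'}\Big(r(B')-\tfrac1{100}\operatorname{dist}(x,B')\Big).$$
It is positive on $X$. Vitali's lemma gives disjoint discs $D_\alpha=B(z_\alpha,\rho_\alpha)$ with $z_\alpha\in X$, $\rho_\alpha=\rho(z_\alpha)$ and $X\subset\bigcup3D_\alpha$.

On $50D_\alpha$ we have $\rho_\alpha/2\le\rho\le3\rho_\alpha/2$. So two intersecting discs $50D_\alpha$, $50D_\beta$ have comparable radii, and each meets a bounded number of the others. If $B'$ attains the maximum at $z_\alpha$, then $50D_\alpha\subset151B'\subset\operatorname{int}G$.

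If $10B_i$ meets $50D_\alpha$, so does the parent of $B_i$. That parent has radius at most $3\rho_\alpha/2$, by the definition of $\rho$. It therefore lies in $53\overline D_\alpha$. By (4),
$$\sum\{r_i:\ 10B_i\cap50D_\alpha\ne\emptyset\}\le53\rho_\alpha/K. \tag{5}$$
Put $k_\alpha=\#(X\cap15D_\alpha)$ and $e_\alpha=\mathcal D(15D_\alpha\setminus\bigcup B_i)$. Bounded overlap gives
$$\sum k_\alpha\le Ck,\qquad\sum e_\alpha\le C\mathcal D\Big(G\setminus\bigcup B_i\Big). \tag{6}$$

**Step 2: an approximate rotation field.** Take a Whitney cover of $\mathbb R^2\setminus X$ by discs $U_l=B(y_l,d(y_l)/10)$ such that the $3U_l$ have bounded overlap. Take a subordinate smooth partition of unity with $|\nabla\chi_l|\le C/d$.

If $3U_l$ lies in the domain of the pair, let $R_l$ be the rotation given by Lemma 3(a) with $p=2$. Otherwise let $R_l=I$. Set
$$R=\sum\chi_lR_l,\qquad q=|F-R|+d\,|\nabla R|+\operatorname{dist}(F,SO(2)).$$
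Since $\sum\nabla\chi_l=0$, we have $q\le C\sum_l1_{U_l}|F-R_l|$. If $y\in U_l\cap O\cap10D_\alpha$, then $3U_l\subset B(y,d(y)/2)\subset15D_\alpha\setminus\bigcup B_i$. Therefore
$$\int_{O\cap10D_\alpha}q^2\le Ce_\alpha. \tag{7}$$

Let $\gamma\subset O$ be a closed curve made of arcs of circles on which line integrals of $P$ are the usual ones. Fix $y_0\in\gamma$, and let $R_0$ be a rotation nearest to $R(y_0)$. For $y\in\gamma$,
$$|F(y)-R_0|\le2|F(y)-R(y_0)|+\operatorname{dist}(F(y),SO(2))\le2q(y)+2\int_\gamma\frac qd .$$
Thus (2) gives
$$\Big|\oint_\gamma P\Big|\le C\Big(\max_\gamma d+\operatorname{length}\gamma\Big)\int_\gamma\frac qd . \tag{8}$$

**Step 3: removing long empty annuli.** Fix $\alpha$, and rescale so that $D=D_\alpha$ is the unit disc. For $x\in X\cap5D$, let $r_x$ be the largest $r\in(0,1]$ such that the annulus $\{r/10<|\cdot-x|<10r\}$ contains no point of $X$. Put
$$Z_x=\overline B(x,r_x),\qquad T=4D\setminus\bigcup_xZ_x .$$
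We claim that
$$\int_Td^{-2}\le Ck_\alpha. \tag{9}$$

The part where $d\ge1$ contributes at most $16\pi$. For the rest, choose nested sets $N_{-5}\subset N_{-4}\subset\cdots$, where $N_m$ is a maximal $2^{-m}$-separated subset of $X\cap15D$. Let $m(z)$ be the first index with $z\in N_m$.

Let $y\in T$ satisfy $2^{-m}\le d(y)<2^{1-m}\le1$, and let $x$ be a nearest point of $X$. Then $x\in5D$ and $r_x<d(y)$. By the maximality of $r_x$, some $x'\in X\cap15D$ satisfies
$$d(y)/10<|x-x'|<10d(y).$$
Choose points of $N_{m+5}$ within $2^{-m-5}$ of $x$ and of $x'$. They are distinct and less than $2^{5-m}$ apart. Hence one of them, $z$, is not in $N_{m-5}$, so that $|m(z)-m|\le5$. It follows that
$$|y-z|\le C2^{-m(z)},\qquad d(y)\ge2^{-m(z)}/C.$$
For each $z$, the integral of $d^{-2}$ over the set of such $y$ is at most $C$. Summing over $z$ proves (9).

**Step 4: a good contour.** By Vitali's lemma, choose a disjoint subfamily $\mathcal Z$ of the $Z_x$ whose triples cover all the $Z_x$. It has at most $k_\alpha$ members, and $\sum_{\mathcal Z}r(Z)^2\le C$. On $A_Z=4Z\setminus3Z$ we have $2r(Z)\le d\le4r(Z)$. So the annuli $A_Z$ have bounded overlap, and $\int_{A_Z}d^{-2}\le C$.

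Let $\mathcal I$ be the set of $t\in(3,4)$ for which $\partial(tD)$ misses every $10B_i$. By (5), $|\mathcal I|\ge1/2$. Let $\mathcal Z_t$ consist of those $Z\in\mathcal Z$ for which $3Z$ meets $\partial(tD)$. A given $Z$ belongs to $\mathcal Z_t$ for a set of $t$ of measure at most $6r(Z)$.

If $t\in\mathcal I$ and $Z\in\mathcal Z_t$, then $A_Z\subset O$. Indeed, for $y_0\in3Z\cap\partial(tD)$, $y\in A_Z$ and any $i$,
$$10r_i<|y_0-x_i|\le7r(Z)+|y-x_i|\le\tfrac92|y-x_i|.$$

For $(s,t)\in(3,4)\times\mathcal I$, define
$$V^{s,t}=tD\cup\bigcup_{Z\in\mathcal Z_t}\operatorname{int}(sZ).$$
Its boundary lies in $(T\cap\partial(tD))\cup\bigcup_{\mathcal Z_t}\partial(sZ)$, which is contained in $O\cap10D$. Integrating in $s$ and $t$ gives
$$\iint\mathcal H^1(\partial V^{s,t})\le C+C\sum_{\mathcal Z}r(Z)^2\le C.$$
By (7), (9) and Cauchy–Schwarz, it also gives
$$\iint\int_{\partial V^{s,t}}\frac qd\le\int_{T\cap O}\frac qd+6\sum_{\mathcal Z}\int_{A_Z\cap O}\frac qd\le C\sqrt{k_\alpha e_\alpha}.$$
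Choose $(s,t)$ by Markov's inequality, avoiding the null set of exceptional circles. Undoing the scaling, we obtain a finite union of discs $V_\alpha$ with $3D_\alpha\subset V_\alpha\Subset10D_\alpha$, $\partial V_\alpha\subset O$, and
$$\mathcal H^1(\partial V_\alpha)\le C\rho_\alpha,\qquad\rho_\alpha\int_{\partial V_\alpha}\frac qd\le C\sqrt{k_\alpha e_\alpha}. \tag{10}$$

**Step 5: summation.** Order the indices and put $V'_\alpha=V_\alpha\setminus\bigcup_{\beta<\alpha}V_\beta$. Each $B_i$ lies in exactly one of these sets and misses all their boundaries.

The oriented boundary of $V'_\alpha$ is a finite sum of closed curves with no arcs in common. These arcs lie on the boundaries $\partial V_\beta$ for which $10D_\beta$ meets $10D_\alpha$. There are boundedly many such $\beta$, all with $\rho_\beta\simeq\rho_\alpha$; write $\beta\sim\alpha$ for them. On each of the closed curves, both $d$ and the length are at most $C\rho_\alpha$. By (8) and (10),
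$$\Big|\sum_{x_i\in V'_\alpha}b_i\Big|=\Big|\oint_{\partial V'_\alpha}P\Big|\le C\sum_{\beta\sim\alpha}\sqrt{k_\beta e_\beta}.$$
Sum over $\alpha$, and use Cauchy–Schwarz and (6). ∎

## 5. The sharp lower bound for the self-energy

For a family of disjoint closed discs $G$ covering the cores, write $z_G$ for the centre of $G$ and $b_G=\sum_{x_i\in G}b_i$.

**Proposition 7.** *Suppose $E+E^{\rm core}\le Ch^2$. Fix $\eta\in(0,1)$, and let $\sigma=\sigma_\varepsilon\in[\theta^{3/4},\ell^{-2}]$. For small $\varepsilon$, the cores are covered by a family $\mathcal G$ of disjoint closed discs, of total radius at most $\sigma$, such that*
$$(1-\eta)\,\varepsilon\log\frac\sigma\theta\sum_{G\in\mathcal G,\ G\subset\Omega}\Sigma(b_G)\le E\Big(\bigcup\mathcal G\Big)+o(h^2). \tag{11}$$
*Moreover $\theta^{-1}\big(\mu_\varepsilon-\sum_{G\subset\Omega}b_G\delta_{z_G}\big)\to0$ in distributions.*

*Proof.* Replace $W$ by $\min\{W,C_1\operatorname{dist}^2(\cdot,SO(2))\}$ with $C_1$ large. This lowers $E$ and leaves $W$ unchanged near $SO(2)$. So we may assume $E\simeq\mathcal D$.

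The bound on $E^{\rm core}$ gives $\sum|b_i|\le C\theta\ell$. Hence there are at most $Cn\ell$ cores, of total radius at most $C\theta\ell$. Give each core the *charge* $b_i$, and give each parent the sum of the charges of its children. We denote the charge of a disc $B$ by $b_B$.

**Step 1: reducing the number of holes.** Let $\mathcal B_0$ be a reduction of the cores, and obtain $\mathcal B_1,\mathcal B_2,\dots$ by $4$-steps. Put $m=\lceil\sqrt\ell\,\rceil$. By telescoping, some $j\in[m,2m)$ satisfies
$$E\Big(\bigcup\mathcal B_{j+1}\setminus\bigcup\mathcal B_j\Big)+\varepsilon^2(\#\mathcal B_j-\#\mathcal B_{j+1})\le Ch^2/\sqrt\ell=C\varepsilon^2n\sqrt\ell. \tag{12}$$
The members of $\mathcal B_{j+1}$ contained in $\Omega$ are of three kinds.

- Discs with at least two children. By (12) there are at most $Cn\sqrt\ell$ of them.
- Discs $4B$ with a single child $B$ of nonzero charge. Lemma 3(b) gives $E(4B\setminus B)\ge c\varepsilon^2$. So again there are at most $Cn\sqrt\ell$ of them.
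- Discs $4B$ with a single child of zero charge. We fill these using Lemma 3(c). By (12), the total added energy is $o(h^2)$.

Let $\mathcal C_0$ be $\mathcal B_{j+1}$ without the filled discs. We now have a pair on $\Omega\setminus\bigcup\mathcal C_0$ whose energy satisfies
$$\tilde E(O)\le E(O)+o(h^2)\quad\text{uniformly in }O. \tag{13}$$
At most $Cn\sqrt\ell$ members of $\mathcal C_0$ lie in $\Omega$. The total radius of $\mathcal B_{j+1}$ is at most $s_0:=C4^{2m}\theta\ell=\theta e^{O(\sqrt\ell)}$.

**Step 2: growth.** Take $K$ and $\delta$ from Lemma 5. Let $N$ be the largest integer with $K^Ns_0\le\sigma/2$. Since $\log(\sigma/\theta)\ge\ell/4$,
$$(N-1)\log K=(1+o(1))\log(\sigma/\theta). \tag{14}$$
Obtain $\mathcal C_1,\dots,\mathcal C_N$ from $\mathcal C_0$ by $K$-steps. Because $|b_i|\le r_i$, each disc in these families satisfies $|b_B|\le4^{-m}r(B)\le\delta r(B)$.

Let $\mathcal C_N^*$ consist of the members of $\mathcal C_N$ contained in $\Omega$, and let $\mathcal C_l^*$ consist of their descendants in $\mathcal C_l$. The circulation of the new pair around each of these discs is its charge. Put
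$$k_l=\#\mathcal C_l^*,\qquad H_l=\bigcup\mathcal C_l^*,\qquad\mathfrak m=\sum_{G\in\mathcal C_N^*}\Sigma(b_G).$$

Fix $l\le N-2$. By the triangle inequality, $\mathfrak m\le\sum_{G\in\mathcal C^*_{l+2}}\Sigma(b_G)$. For $G\in\mathcal C_{l+2}^*$, let $k_G$ be the number of members of $\mathcal C_l$ inside $G$.

If $k_G=1$ and $B$ is that member, then $KB\in\mathcal C^*_{l+1}$. Lemma 5 and (1) give
$$(1-\eta)\,\varepsilon\Sigma(b_G)\log K\le\tilde E(KB\setminus B).$$
For the remaining discs, $\sum k_G\le2\sum(k_G-1)=2(k_l-k_{l+2})$. Apply Proposition 6 to each of them, and then Cauchy–Schwarz. Altogether,
$$(1-\eta)\,\varepsilon\mathfrak m\log K\le\tilde E(H_{l+1}\setminus H_l)+C_K\,\varepsilon\sqrt{(k_l-k_{l+2})\,\tilde E(H_{l+2}\setminus H_l)}.$$
Sum over $l$ and use Cauchy–Schwarz once more:
$$(1-\eta)\,\varepsilon\mathfrak m\,(N-1)\log K\le\tilde E(H_N\setminus H_0)+C_K\,\varepsilon\sqrt{k_0\,\tilde E(H_N\setminus H_0)}. \tag{15}$$
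Since $\varepsilon^2k_0\le Ch^2/\sqrt\ell$, the last term is $O(h^2\ell^{-1/4})=o(h^2)$.

**Step 3: conclusion.** Let $\mathcal G$ be a reduction of $\mathcal C_N$ together with the filled discs. It covers all cores and has total radius at most $\sigma$. The filled discs have zero charge, so $\sum_{G\in\mathcal G,\,G\subset\Omega}\Sigma(b_G)\le\mathfrak m$. Now (11) follows from (13)–(15).

Finally, let $\psi\in C_c^1(\Omega)$. For small $\varepsilon$, every $G$ meeting $\operatorname{supp}\psi$ lies in $\Omega$. Hence
$$\Big|\sum_ib_i\psi(x_i)-\sum_{G\subset\Omega}b_G\psi(z_G)\Big|\le\sigma\|\nabla\psi\|_\infty\sum_i|b_i|=O(\theta/\ell).\qquad∎$$

## 6. Compactness and the liminf inequality

**Proposition 8.** *Let $a\to0^+$ be any sequence. Suppose that $E\le Ca^2$, and that the cores are covered by a family $\mathcal G$ of disjoint closed discs with*
$$\sum_Gr(G)\le Ca^{3/4},\qquad\sum_{G\subset\Omega}|b_G|\le Ca.$$
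*Then, for some rotations $R_\varepsilon$, the fields $J_\varepsilon=1_M(R_\varepsilon^TF-I)/a$ are bounded in $L^{3/2}_{\rm loc}(\Omega)$. The same holds for any rotations that make $J_\varepsilon$ bounded in $L^1_{\rm loc}$.*

*If also $\int_M|P-I|\to0$, $J_\varepsilon\rightharpoonup J$ and $a^{-1}\sum_{G\subset\Omega}b_G\delta_{z_G}\overset*\rightharpoonup\nu$, then $\operatorname{curl}J=-\nu$.*

*Proof.* Fix an open disc $B$ with $5B\subset\Omega$.

**Step 1: extending $f$.** Let the discs grow continuously at rate $\dot r=r$ for $0\le t\le1$, taking a reduction whenever two of them touch. Call the resulting families $\mathcal G(t)$. The annuli swept out are disjoint and have total area at most $Ca^{3/2}$. Since $|\nabla f|^2\le C(1+W(F))$,
$$\int_0^1\sum_{G\in\mathcal G(t)}r(G)\int_{\partial G\cap\Omega}|\nabla f|^2\,d\mathcal H^1\,dt\le Ca^{3/2}.$$
Choose a $t$ for which the sum is at most $Ca^{3/2}$ and $f$ restricts to an $H^1$ function on each circle contained in $\Omega$.

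From now on $G$ ranges over the members of $\mathcal G(t)$ that meet $4B$, and $H$ is their union. For small $\varepsilon$ they lie in $\Omega$. So we still have $\sum|b_G|\le Ca$, and the limit $\nu$ is unchanged in $B$.

Extend $f$ from $\partial G$ into $G$ affinely along radii, giving the centre the mean value of $f$ on $\partial G$. By Poincaré's inequality on circles, the resulting map $\tilde f$ satisfies $\int_H|\nabla\tilde f|^2\le Ca^{3/2}$. Since $|H|\le Ca^{3/2}$, Hölder's inequality gives $\|\nabla\tilde f\|_{L^{3/2}(H)}\le Ca$.

**Step 2: a chart adapted to $P$.** Set
$$Y=\sum_Gb_G\otimes\kappa(\cdot-z_G),\qquad v=\sum_G\frac{|b_G|}{|\cdot-z_G|}.$$
Both have norm at most $Ca$ in $L^{3/2}(3B)$. On $4B\setminus H$ we can write $P-Y=I+\nabla u$.

Join $x,y\in3B\setminus H$ by their segment, with detours along the shorter arcs of slightly enlarged discs $G$. This path has length at most $\frac\pi2|x-y|$. Along it, the polar angle about $z_G$ changes by the angle that the segment subtends at $z_G$. That angle is at most $\pi|x-y|/|x-z_G|$. Therefore
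$$|u(x)-u(y)|\le\Big(\frac\pi8+\frac{v(x)}2\Big)|x-y|.$$
So $u$ is $\frac12$-Lipschitz on $T=\{x\in3B\setminus H:v(x)\le1/5\}$. By Chebyshev's inequality, $|3B\setminus T|\le Ca^{3/2}$.

Extend $u|_T$ by Kirszbraun's theorem and add the identity. This gives a map $\Phi$ with $|\nabla\Phi-I|\le1/2$ and $\nabla\Phi=P-Y$ a.e. on $T$. In particular
$$\|P-\nabla\Phi\|_{L^{3/2}(3B\setminus H)}\le Ca.$$

**Step 3: rigidity.** Consider the pair $(\tilde f,\nabla\Phi)$ on $3B$, and put $F'=\nabla\tilde f(\nabla\Phi)^{-1}$. Outside $H$,
$$|F'-F|\le2|F|\,|P-\nabla\Phi|\le C\big(\operatorname{dist}(F,SO(2))+|P-\nabla\Phi|\big).$$
Together with Step 1, this gives $\|\operatorname{dist}(F',SO(2))\|_{L^{3/2}(3B)}\le Ca$. Lemma 3(a) yields a rotation with $\|F'-R_\varepsilon\|_{L^{3/2}(B)}\le Ca$. Also
$$\|F-R_\varepsilon\|_{L^{3/2}(M\cap H)}\le C\big(|H|^{2/3}+E^{1/2}\big)\le Ca.$$
Hence $J_\varepsilon$ is bounded in $L^{3/2}(B)$.

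Since $|\Omega\setminus M|\to0$, two choices of rotations that both bound $J_\varepsilon$ in $L^1$ on a common open set differ by $O(a)$. As $\Omega$ is connected, one choice works for every $B$. This proves both boundedness claims.

**Step 4: the curl.** Let $g_\varepsilon=(R_\varepsilon^T\tilde f-\Phi)/a$. On $T$,
$$J_\varepsilon P=\nabla g_\varepsilon-Y/a.$$
All three terms are bounded in $L^{3/2}(B)$, and $|B\setminus T|\to0$. So the identity holds on $B$ up to an error that tends to zero in $L^1$. Since $1_MP\to I$ boundedly in measure, $J_\varepsilon P\rightharpoonup J$. Taking the curl gives $\operatorname{curl}J=-\nu$ in $B$. ∎

**Proof of Theorem 1(1).** Apply Proposition 7 with $\eta=1/2$ and $\sigma=\theta^{3/4}$. Since $h^2=\varepsilon\theta\ell$, it gives $\sum_{G\subset\Omega}|b_G|\le C\theta$. So a subsequence of $\mu_\varepsilon/\theta$ converges in distributions to a finite measure $\mu$.

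We have $h+\theta\le Ca$, so Proposition 8 applies. Along a further subsequence, $J_\varepsilon\rightharpoonup J$ in $L^{3/2}_{\rm loc}$, and
$$\operatorname{curl}J=-(\lim\theta/a)\,\mu .$$
Since $|\sqrt{F^TF}-I|\le C\operatorname{dist}(F,SO(2))$, we may also assume $S_\varepsilon\rightharpoonup S$ in $L^2$.

For every matrix $A$,
$$\Big|\sqrt{(I+A)^T(I+A)}-I-\operatorname{sym}A\Big|\le C\min\{|A|,|A|^2\}\le C|A|^{3/2}.$$
Hence $\operatorname{sym}J_\varepsilon-(h/a)S_\varepsilon\to0$ in $L^1_{\rm loc}$.

If $\lambda=\infty$, then $\operatorname{sym}J=0$. Thus $J=w\mathsf j$ with $Dw=\mu$, and $w\in BV(\Omega)\subset L^2(\Omega)$.

If $\lambda<\infty$, then $\operatorname{sym}J=S$ and $\operatorname{curl}J=-\lambda\mu$. The field
$$Y_\mu(x)=\int_\Omega d\mu(y)\otimes\kappa(x-y)$$
lies in $L^{3/2}(\Omega)$ and has curl $\mu$. So $J+\lambda Y_\mu$ is a gradient whose symmetric part lies in $L^{3/2}(\Omega)$. Korn's inequality gives $J\in L^{3/2}(\Omega)$, and (F4) gives $J\in L^2(\Omega)$. ∎

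**Proof of Theorem 1(2).** Pass to a subsequence along which $E/h^2$ tends to its lower limit, which we may assume is finite. The preceding proof, with the given rotations, shows that $(\mu,J,S)\in\mathcal A_\lambda$.

Apply Proposition 7 with $\sigma=\ell^{-2}$, and put $H=\bigcup\mathcal G$. Now $\log(\sigma/\theta)=(1+o(1))\ell$. So (11) and lower semicontinuity give
$$\liminf E(H)/h^2\ge(1-\eta)\int_\Omega\Sigma(\mu).$$
Where $\det F>0$ we have $W(F)=W(I+hS_\varepsilon)$. Both $H$ and $\{\det F\le0\}$ have vanishing measure. Apply Lemma 4 with a weight equal to $\det P$ off these sets and to $0$ on them. It gives
$$\liminf E(\Omega\setminus H)/h^2\ge\int_\Omega Q(S).$$
Add the two bounds and let $\eta\to0$. ∎

## 7. Recovery sequences

We place all dislocations on walls, with spacing of order $1/n$. This produces the logarithm $\ell$.

Fix an open square containing $\overline\Omega$. A field is *polygonal* if it is constant on each piece of a finite polygonal partition of this square.

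**Lemma 9.** *Let $p\in\{1,2\}$, and let $Y\in L^p(\Omega;\mathbb R^{2\times2})$ be such that $\operatorname{curl}Y$ is a finite measure. There are polygonal fields $Y_k\to Y$ in $L^p(\Omega)$ with*
$$\limsup\int_{\overline\Omega}\Sigma(\operatorname{curl}Y_k)\le\int_\Omega\Sigma(\operatorname{curl}Y).$$
*If $Y$ is skew-symmetric, the $Y_k$ can be chosen skew-symmetric.*

*Proof.* We first reduce to smooth $Y$. Take a finite partition of unity $\chi_j$ on $\overline\Omega$ adapted to the Lipschitz charts. Mollify each $\chi_jY$ with a shifted mollifier that samples only points of $\Omega$, and sum. We have
$$\operatorname{curl}(\chi_jY)=\chi_j\operatorname{curl}Y+Y(\nabla\chi_j)^\perp .$$
By convexity, the mollified first terms have total $\Sigma$-mass at most $\int_\Omega\Sigma(\operatorname{curl}Y)$. The sum of the mollified second terms tends to $0$ in $L^1(\Omega)$. So we may assume that $Y$ is smooth on $\mathbb R^2$. This step preserves skew-symmetry.

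Take a fine regular triangulation. For a triangle $T$ with inradius $\varrho$, the function $\psi_T=-\frac\varrho2\operatorname{dist}(\cdot,\partial T)$ is convex and piecewise affine on $T$. The field $(\nabla\psi_T)^\perp$ has constant tangential component $\varrho/2$ on $\partial T$. Its curl inside $T$ is the nonnegative measure $\Delta\psi_T$, of mass $|T|$.

Let $c_T$ be the mean of $\operatorname{curl}Y$ on $T$. By Stokes' theorem there is a unique constant matrix $A_T$ such that
$$Y_k:=A_T+c_T\otimes(\nabla\psi_T)^\perp$$
has the same line integral as $Y$ along each edge of $T$. The tangential traces of $Y_k$ match across the edges. The curl of $Y_k$ in $T$ has $\Sigma$-mass $|T|\Sigma(c_T)\le\int_T\Sigma(\operatorname{curl}Y)$. As the mesh size tends to zero, $Y_k\to Y$ uniformly. This proves the first claim.

If $Y=w\mathsf j$, first replace $w$ by a piecewise affine interpolant. Then use $k^{-1}\lfloor kw+t\rfloor$. By the coarea formula, the average over $t\in(0,1)$ of the $\Sigma$-mass of its derivative on $\overline\Omega$ equals $\int_\Omega\Sigma(\nabla w)$. Choose a $t$ for which the mass is at most this average. ∎

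**Lemma 10.** *Let $A_\varepsilon$ be polygonal fields on a fixed partition with edges $\Gamma$. Suppose that $|A_\varepsilon-I|\le C(h+\theta)$ and*
$$\operatorname{curl}A_\varepsilon=\theta\sum_\Gamma\xi^\Gamma_\varepsilon\,\mathcal H^1|_\Gamma,\qquad\xi_\varepsilon^\Gamma\to\xi^\Gamma.$$
*Put $\mu=\sum\xi^\Gamma\mathcal H^1|_\Gamma$ and $\mathfrak s=\int_{\overline\Omega}\Sigma(\mu)$. There are configurations with $r_i=|b_i|$, and sets $\mathcal N$ of area $O(1/n)$ containing the cores, such that:*

- *$P=A_\varepsilon$ and $F=A_\varepsilon^{-1}$ on $\Omega\setminus\mathcal N$;*
- *$\mu_\varepsilon/\theta\overset*\rightharpoonup\mu$ in $\Omega$;*
- *$\limsup E(\mathcal N)/h^2\le\mathfrak s$;*
- *with $C_0$ independent of the partition and of $A_\varepsilon$,*
$$\limsup\Big(\frac1\theta\sum|b_i|+\frac1{h^2}\int_{\mathcal N\cap M}\big(|F-I|^2+|P-I|^2\big)\Big)\le C_0\mathfrak s. \tag{16}$$

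*Proof.* **Positions.** By (F3), write $\xi^\Gamma_\varepsilon=\sum_vc_vv$ with $\sum_vc_vI_0(v)=\Sigma(\xi^\Gamma_\varepsilon)$. Here $v$ ranges over a fixed finite set and the $c_v$ are bounded. For each $\Gamma$ and each $v$ with $c_v>0$, mark the points of $\Gamma$ at distances $1/(c_vn),2/(c_vn),\dots$ from one endpoint. Give these points $p_i$ the Burgers vector $b_i=\varepsilon v$.

Every disc of radius $3/n$ contains boundedly many marked points, and $\partial\Omega$ is Lipschitz. Put $s=c_0/n$ with a small fixed $c_0\in(0,1)$. By comparing areas, we can move the points one at a time, each by less than $1/n$, to points $x_i$ at distance at least $3s$ from one another and from $\partial\Omega$. Then $\theta^{-1}\sum b_i\delta_{x_i}\overset*\rightharpoonup\mu$, and
$$\limsup\frac1{n\varepsilon^2}\sum_{x_i\in\Omega}I_0(b_i)\le\mathfrak s. \tag{17}$$

**The frame.** On a line with unit tangent $\tau$, the matrix measure $g\otimes\tau^\perp\mathcal H^1$ has curl $g'$, the derivative of $g$ along the line. For each $(\Gamma,v)$, the measure $\varepsilon v\big(\sum\delta_{p_i}-c_vn\mathcal H^1|_\Gamma\big)$ has a primitive bounded by $\varepsilon|v|$ on the whole line containing $\Gamma$. Similarly, $b_i(\delta_{x_i}-\delta_{p_i})$ has a primitive of size $|b_i|$ supported on $[p_i,x_i]$.

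Adding these, we obtain a matrix measure $Z$ with
$$\operatorname{curl}(A_\varepsilon+Z)=\sum b_i\delta_{x_i},\qquad|Z|(B(x,s))\le C\varepsilon s\quad\text{for all }x.$$
It is supported within $1/n$ of the lines containing the edges. Let $\mathcal N$ be the $2/n$-neighbourhood of these lines.

Let $\varphi$ be a radial mollifier supported in $\{1/2<|x|<1\}$, and put $\zeta(x)=\int_{|y|>|x|}\varphi$. Then $\operatorname{curl}(\zeta\,b\otimes\kappa)=b(\delta_0-\varphi)$. With $\varphi_s=s^{-2}\varphi(\cdot/s)$, define near $\overline\Omega$
$$P'=(A_\varepsilon+Z)*\varphi_s+\sum_i\zeta\Big(\frac{\cdot-x_i}s\Big)\,b_i\otimes\kappa(\cdot-x_i).$$
Then $\operatorname{curl}P'=\sum b_i\delta_{x_i}$. Since $|Z*\varphi_s|\le C\varepsilon/s\le C\theta$, the first term is $I+O(h+\theta)$.

On $B(x_i,s/2)$ the first term is curl-free, so it equals $I+\nabla g_i$ with $g_i(x_i)=0$. Put
$$P=P'-\sum_i\nabla\Big(\zeta\Big(\frac{2(\cdot-x_i)}s\Big)g_i\Big).$$
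The correction is $O(h+\theta)$. Thus
$$P=I+b_i\otimes\kappa(\cdot-x_i)\ \text{ on }B(x_i,s/4),\qquad P=I+O(h+\theta)\ \text{ outside these discs}. \tag{18}$$
Keep the points $x_i\in\Omega$, with cores of radius $|b_i|$. On $M$ we have $|P-I|\le1/(2\pi)<1/4$ for small $\varepsilon$. Since $\Omega$ is simply connected, $P$ is admissible.

**The deformation.** The field $b_i\otimes\kappa-\beta_{b_i}$ is a gradient on $\mathbb R^2\setminus\{0\}$. Its potential has oscillation $O(\varepsilon)$ on each dyadic annulus. Interpolating it with constants on two such annuli gives a map $u_i$ such that:

- $|\nabla u_i|\le C|b_i|/|x|$;
- $u_i$ is constant for $|x|\le\ell\varepsilon$ and vanishes for $|x|\ge s/4$;
- $\nabla u_i=b_i\otimes\kappa-\beta_{b_i}$ for $2\ell\varepsilon<|x|<s/8$.

Here $\ell\varepsilon\ll s$, because $\theta\ell\to0$. Set $f=\mathrm{id}+\sum_iu_i(\cdot-x_i)$. Outside $\mathcal N$ we have $P=A_\varepsilon$ and $F=A_\varepsilon^{-1}$.

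**The energy.** Write $r=|x-x_i|$. There are three regions.

For $2\ell\varepsilon<r<s/8$, we have $F-I=-\beta_{b_i}(x-x_i)P^{-1}$, and $F,P\to I$ uniformly. So $W(F)\det P=Q(\beta_{b_i})+o(\varepsilon^2/r^2)$. This annulus contributes $I_0(b_i)\ell+o(\varepsilon^2\ell)$.

For $|b_i|<r<2\ell\varepsilon$, we have $|F-I|\le\min\{1/5,C\varepsilon/r\}$. Indeed, for $r\le\ell\varepsilon$ we have $F=P^{-1}$ and $|P^{-1}-I|\le1/(2\pi-1)<1/5$. Since $W(F)\le C|F-I|^2$ when $|F-I|\le1/5$, this region contributes $O(\varepsilon^2\log\ell)=o(\varepsilon^2\ell)$.

On the rest of $\mathcal N$, we have $|F-I|+|P-I|\le C(h+\theta)$. Its total contribution is at most $C(h^2+\theta^2)/n=Ch^2(1/n+1/\ell)=o(h^2)$.

There are $O(n)$ dislocations, so (17) gives the energy bound. The same decomposition bounds the integral in (16) by $C\ell\sum|b_i|^2+o(h^2)$, with $C$ independent of the partition. Since $\varepsilon|b_i|+|b_i|^2\le CI_0(b_i)$, (16) follows from (17). ∎

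**Proof of Theorem 1(3).** We choose polygonal approximations as follows.

- If $\lambda=0$, then $J=\nabla u$ with $u\in H^1(\Omega)$. Let $J_k\to J$ in $L^2$ be gradients of continuous piecewise affine maps. Let $Y_k$ approximate $Y_\mu$ as in Lemma 9, with $p=1$. Put $A_\varepsilon=I-hJ_k+\theta Y_k$.
- If $0<\lambda<\infty$, let $J_k$ approximate $J$ as in Lemma 9, with $p=2$. Put $A_\varepsilon=I-hJ_k$.
- If $\lambda=\infty$, let $J_k=w_k\mathsf j$ approximate $J$ as in Lemma 9, with $p=2$. Let $S_k\to S$ in $L^2$ be symmetric and polygonal. Put $A_\varepsilon=\big(e^{\theta w_k\mathsf j}(I+hS_k)\big)^{-1}$.

In the first two cases set $S_k=\operatorname{sym}J_k$. For fixed $k$, Lemma 10 applies in each case. Its limit measures $\mu_k$ satisfy
$$\mu_k\overset*\rightharpoonup\mu\ \text{ in }\Omega,\qquad\limsup_k\int_{\overline\Omega}\Sigma(\mu_k)\le\int_\Omega\Sigma(\mu).$$

Take $R_\varepsilon=I$. Outside $\mathcal N$ we have $J_\varepsilon\to J_k$, $S_\varepsilon\to S_k$ and $h^{-2}W(F)\det P\to Q(S_k)$, all uniformly. In the third case this uses frame indifference. By (16) and $|\mathcal N|\to0$, the strains converge in $L^1(\Omega)$. Moreover,
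$$\limsup_{\varepsilon\to0}E/h^2\le\int_\Omega Q(S_k)+\int_{\overline\Omega}\Sigma(\mu_k).$$
The upper limits as $\varepsilon\to0$ of
$$\|J_\varepsilon\|_{L^2},\qquad\|S_\varepsilon\|_{L^2},\qquad a^{-1}\|P-I\|_{L^2(M)},\qquad\theta^{-1}\sum|b_i| \tag{19}$$
are bounded independently of $k$.

Let $k=k(\varepsilon)\to\infty$ slowly enough. The resulting configurations converge to $(\mu,J,S)$, keep the quantities (19) bounded, and satisfy $\limsup E/h^2\le\mathcal F_\lambda(\mu,J,S)$. Also $E^{\rm core}\le C\varepsilon\theta=o(h^2)$. Part (2) gives the matching lower bound. ∎

## 8. Proof of Corollary 2

Put $\hat h^2=\max\{n^2\varepsilon^2,n\varepsilon^2|\log\varepsilon|\}$. In the first two regimes $\ell/|\log\varepsilon|\to1$, so $\hat h/h\to1$, and $\lambda$ is $0$ or $1$ respectively. In the third regime $\hat h=\theta\gg h$.

**Lower bound.** A sequence that converges in the sense of [KM, §§5.3, 6] has the following properties, where $x_i$ is a point of the $i$-th hole.

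- The bodies embed in $\Omega$ with uniform bi-Lipschitz constants, and $\|P-I\|_{L^2}\to0$.
- The $i$-th hole has diameter and perimeter $O(|b_i|)$, and $\sum|b_i|\le C\theta$.
- $|P-I|(x)\le C\max_i|b_i|/|x-x_i|+o(1)$.
- The Burgers measures, carried by the boundaries of the holes and divided by $\theta$, converge to $\mu$.
- $(R_\varepsilon^T\nabla f-P)/\hat h\rightharpoonup J$ in $L^2$.

Remove the discs $\overline B(x_i,\Lambda|b_i|)$, with $\Lambda$ large and fixed. For small $\varepsilon$ this gives configurations in our sense, with no more energy and with $E^{\rm core}=o(h^2)$. On a $C^1$ test function, the Burgers measure differs from $\mu_\varepsilon$ by $O(\sum|b_i|^2)=o(\theta)$. Since $1_MP^{-1}\to I$ boundedly in measure, $1_M(R_\varepsilon^TF-I)/\hat h\rightharpoonup J$ in $L^2$.

We may assume $E\le C\hat h^2$. In the first two regimes, pass to a subsequence along which $S_\varepsilon$ converges weakly, and apply Theorem 1(2). In the third regime, Lemma 4 gives $\liminf E/\theta^2\ge\int Q(J)$. Proposition 8, with $a=\theta$ and $\mathcal G$ a reduction of the cores, gives $\operatorname{curl}J=-\mu$.

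**Upper bound.** In the first two regimes use the sequences of Section 7. In the third, take $J_k$ from Lemma 9 and apply Lemma 10 to $A_\varepsilon=I-\theta J_k$. Since $h\ll\theta$, we get $E/\theta^2\to\int Q(J_k)$ and $1_M(F-I)/\theta\to J_k$ in $L^2$. Take a diagonal sequence as before.

It remains to check that these sequences are admissible and convergent in the sense of [KM]. The frame $P$ is smooth. By (18), it equals their model dislocation [KM, §3.2] on $\{|b_i|\le|x-x_i|<s/4\}$, so the inner boundaries are regular.

If $k(\varepsilon)$ grows slowly enough, then $s/\varepsilon\to\infty$ and the error in (18) tends uniformly to zero. The first property gives the collars required in their definition of a body. The second gives their pointwise distortion bound. The bounds (19) give their global distortion bound, the weak-* convergence of the Burgers measures, and the weak $L^2$ convergence of the strains. Finally, any limiting rotation $U$ is obtained by replacing $f$ with $Uf$. ∎
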